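\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[page]{appendix}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\nr}{\operatorname{nr}}
\renewcommand{\vec}[1]{\boldsymbol{#1}}

\begin{document}

\title{Exotic presentations of $Q_{4n}$ and the $D(2)$ property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-12mm}
\begin{abstract}
We give a family of balanced presentations of the quaternion group $Q_{4n}$ which realises every minimal $D(2)$--complex. Hence all quaternion groups have the $D(2)$ property. We extend this to all finite 3--manifold groups, and to all groups with 4--periodic cohomology outside one family.
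\end{abstract}

{\tiny\noindent{\bf MSC classes} Primary: 57K20, 57M05. Secondary: 20C05, 20F05, 16H10, 11R52, 55P15}

\section{Introduction}

The quaternion groups $Q_{4n}$ have long been the main source of candidate counterexamples to Wall's $D(2)$ problem with finite fundamental group \cite{John,Beyl}. The number of their minimal algebraic 2--complexes grows super-exponentially in $n$ \cite{Nich2}, and very few of these have been matched with presentations. The first non-standard one to be realised was found by Mannan and Popiel, for $Q_{28}$ \cite{MP}. The problem has so far been settled only for $n\leq 8$ \cite{HN}.

We settle it for every $n$, using one family of presentations with two integer parameters. Write $X_{\mathcal Q}$ for the Cayley complex of a presentation $\mathcal Q$.

\bigskip
\noindent{\bf Theorem A.} {\sl Every quaternion group $Q_{4n}$, $n\geq2$, has the $D(2)$ property. More precisely, if $p\geq1$ and $2p+1$ divides $k$, then
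$$\E_{p,k}=\langle x,y,w\mid yxy^{-1}=x^{-1},\ \ xw^px^{-1}=w^{p+1},\ \ x^ny^{-2}=w^pyw^{(p+1)k}y^{-1}\rangle$$
presents $Q_{4n}$, and every $D(2)$--complex $Y$ with fundamental group $Q_{4n}$ is homotopy equivalent to the wedge of some such $X_{\E_{p,k}}$ with $\chi(Y)-1$ copies of $S^2$.}

\bigskip
Here a $D(2)$--complex is a finite connected cell complex of dimension at most 3 whose third cohomology vanishes for all local coefficients. A group has the $D(2)$ property if each $D(2)$--complex with that fundamental group is homotopy equivalent to a finite 2--complex. Wall \cite{Wall} asked whether this always holds. Counterexamples with infinite fundamental group have recently appeared \cite{OAI,BBMN,Ivan}, but they leave the case of finite groups open.

For $Q_{4n}$, the property was proved by Johnson for $n\leq5$ \cite{John}, by Nicholson for $n=7$ using the Mannan--Popiel presentation \cite{Nich1}, and by Hofmann and Nicholson for $n=6,8$ \cite{HN}. The last two authors conjectured that it holds for all $n$. They also conjectured that $Q_{4n}$ has homotopically distinct balanced presentations for all $n\geq6$, and proved this when $n$ is an odd multiple of one of $6,\dots,12$. By \cite[Theorem A]{Nich2}, if $Q_{4n}$ has the $D(2)$ property then such presentations exist exactly when $n\geq6$. Thus Theorem A proves both statements.

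The method reaches well beyond quaternion groups. We use Milnor's notation \cite{Miln} for the groups $Q(8a,b,c)$, which is recalled in \S\ref{other}.

\bigskip
\noindent{\bf Theorem B.} {\sl Every finite group $G$ with 4--periodic cohomology has a balanced presentation. It has the $D(2)$ property, except possibly when $G\cong Q(8a,b,c)\times C_m$ with $a$ odd and at least two of $a,b,c$ greater than $1$. In particular every finite 3--manifold group has the $D(2)$ property.}

\bigskip
The existence of balanced presentations was left open in \cite{Nich1} and \cite{Hill}. For some of Milnor's groups it is due to Neumann \cite{Neum}. We do not know whether the excepted groups have the $D(2)$ property.

The presentations in \cite{MP,HN} all keep the relation $y^2=x^n$. It was conjectured that presentations of this shape suffice (\cite[Conjecture 6.1]{MP}, and the second half of \cite[Conjecture 1.1]{HN}). This is false.

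\bigskip
\noindent{\bf Theorem C.} {\sl For each $n\geq600$, some $\E_{p,k}$ presenting $Q_{4n}$ has a second homotopy module different from that of every presentation $\langle x,y\mid y^2=x^n,\ W\rangle$ of $Q_{4n}$, under all identifications of the presented groups.}

\bigskip
We have not tried to optimise the number $600$.

Our starting point is the correspondence between $D(2)$--complexes and projective modules due to Johnson \cite{John} and Nicholson \cite{Nich1}. As in \cite{MP,HN}, we alter a relator and describe the effect on $\pi_2$ by an ideal of the group ring. What is new is an auxiliary generator $w$, subject to a Baumslag--Solitar relation. (Such relations are a familiar way to force a generator to be trivial, as in \cite{MS}.) It lets us twist the standard module by arbitrary unipotent matrices at a few chosen primes. An $\ell$--adic analogue of Hedlund's theorem on horocycles \cite{Hedl} then shows that these twists give every stably free module of rank one. Consequently we never need to classify those modules.

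\section{The standard presentation}\label{stan}

Modules are finitely generated left modules. We write $\Sigma$ for the sum of the elements of a finite group. For a prime $s$, we write $\Z_s$ for the $s$--adic integers, and a subscript $s$ on a module denotes completion.

It costs little to work with a larger class of groups. For coprime $n\geq2$ and $m\geq1$, let $\Pi=\Pi(n,m)$ be the group presented by
$$\PP=\langle x,y\mid yxy^{-1}=x^{-1},\ \ x^n=y^{2m}\rangle ,$$
so that $\Pi(n,1)=Q_{4n}$. Let $\vec{E_1},\vec{E_2}\in C_2(\widetilde{X_\PP})$ correspond to the relators $yxy^{-1}x$ and $R=x^ny^{-2m}$.

The first relation defines the Klein bottle group, in which $\langle x,y^2\rangle\cong\Z^2$ has index two. The normal closure of $R$ there is generated by $x^{\pm n}y^{-2m}$. Hence $|\Pi|=4nm$ and $x$ has order $2n$. Choose $t$ so that $R,t$ is a basis of $\Z^2$. Then $t$ generates the subgroup $B=\langle x,y^2\rangle$ of $\Pi$. Put $\tau=t-1$.

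\begin{lemma}\label{stanpi2}
The module $\pi_2(X_\PP)$ is generated by an element $\vec u=u_1\vec{E_1}+\tau\vec{E_2}$ with annihilator $\Z\Sigma$.
\end{lemma}

\begin{proof}
The orientable interval bundle over the Klein bottle has boundary a torus with fundamental group $\langle x,y^2\rangle$. Attach a solid torus with meridian $R$ and longitude $t$. The resulting closed orientable 3--manifold is homotopy equivalent to $X_\PP\cup e^3$. The 3--cell is the solid torus cut along a meridian disc, so its boundary has the stated form. The universal cover has $H_2=0$ and $H_3=\Z$, which gives the two assertions.
\end{proof}

We next recall the correspondence of \cite{John,Nich1}, in the form we need. Let $G$ be a finite group with 4--periodic cohomology, and let $X_0$ be the Cayley complex of a balanced presentation of $G$. For a complex $Y$ with fundamental group identified with $G$, let $\kappa_Y\in H^3(G;\pi_2(Y))$ be its $k$--invariant. Write $(\pi_0,\kappa_0)$ for $(\pi_2(X_0),\kappa_{X_0})$.

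A generator of $\operatorname{Ext}^1_{\Z G}(\pi_0,\Z)\cong H^4(G;\Z)$ gives an extension
$$0\to\Z v_0\to L\to\pi_0\to0 .$$
By periodicity $L$ is cohomologically trivial. It is torsion free of $\Z$--rank $|G|$, so it is projective of rank one. For $X_0=X_\PP$ we take $L=\Z\Pi$ and $v_0=\Sigma$.

If $P$ is projective and $v\in P^G$ is primitive, the connecting map $\delta\colon H^3(G;P/\Z v)\to H^4(G;\Z)$ is an isomorphism. Put $\eta=\delta\kappa_0$ and
$$T(P,v)=(P/\Z v,\ \delta^{-1}\eta).$$
When $P$ has rank one, $v$ is unique up to sign. The isomorphism class of this pair then depends only on $P$, and we write $T(P)$.

\begin{lemma}\label{reduce}
Let $Y$ be a $D(2)$--complex with fundamental group $G$.
\begin{enumerate}
\item[\rm(i)] We have $(\pi_2(Y),\kappa_Y)\cong T(P,v)$ for some projective module $P$ of rank $\chi(Y)$ which is stably isomorphic to $L$.
\item[\rm(ii)] If $X$ is a 2--complex with $(\pi_2(X),\kappa_X)\cong(\pi_2(Y),\kappa_Y)$, then $X\simeq Y$.
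\item[\rm(iii)] If $\chi(Y)\geq2$, then $Y$ is homotopy equivalent to the wedge of $X_0$ with $\chi(Y)-1$ copies of $S^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $D(2)$ condition makes $C_3(\widetilde Y)\to C_2(\widetilde Y)$ split injective. Thus $H_3(\widetilde Y)=0$ and $\pi_2(Y^{(2)})\cong\pi_2(Y)\oplus C_3(\widetilde Y)$.

(i) By Tietze's theorem, $Y^{(2)}$ and $X_0$ become homotopy equivalent over $G$ after wedging with 2--spheres. So there are free modules $F_0,F$ and an isomorphism $\pi_0\oplus F_0\to\pi_2(Y)\oplus F$ taking $\kappa_0$ to $\kappa_Y$. Let $P$ be the kernel of the composite surjection
$$L\oplus F_0\to\pi_0\oplus F_0\to\pi_2(Y)\oplus F\to F.$$
Then $P\oplus F\cong L\oplus F_0$ and $P/\Z v_0\cong\pi_2(Y)$. Naturality of $\delta$ for $P\subset L\oplus F_0$ gives $\delta\kappa_Y=\eta$. The rank is determined by the fact that $\pi_2(Y)$ has $\Z$--rank $|G|\chi(Y)-1$.

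(ii) By \cite{MW} the isomorphism is induced by a map $X\to Y$. On universal covers this map is a homology equivalence, so it is a homotopy equivalence.

(iii) Let $r=\chi(Y)$. Bass cancellation \cite[IV.3.5]{Bass} gives $P\cong L\oplus\Z G^{r-1}$. As $L$ is projective, $L_G\cong\Sigma L=\Z v_0$. So there is a map $\Z G\to L$ with $\Sigma\mapsto v_0$, and lifting $L\to L_G\cong\Z$ gives a map $L\to\Z G$ with $v_0\mapsto\Sigma$. Hence automorphisms of $P$ induce all elementary matrices on $P^G\cong\Z^r$, and we may move $v$ to $(v_0,0)$. Now apply (ii).
\end{proof}

To prove the $D(2)$ property for $G$, it therefore suffices to realise $T(P)$ by a presentation, for each rank one projective $P$ stably isomorphic to $L$.

\section{The new presentations}\label{pressec}

Let $p\geq1$ and $k$ be integers. Throughout we write $q=p+1$. Define
$$\E_{p,k}=\langle x,y,w\mid yxy^{-1}=x^{-1},\ \ xw^px^{-1}=w^q,\ \ x^ny^{-2m}=w^pyw^{qk}y^{-1}\rangle .$$

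\begin{lemma}\label{trick}
Suppose that elements $x,w,v$ of a group satisfy
$$xw^px^{-1}=w^q,\qquad xv^qx^{-1}=v^p,$$
and that $x$ commutes with $w^pv^{qk}$. Then $w=v^k$ and $w^pv^{qk}=w^{p+q}=1$.
\end{lemma}

\begin{proof}
Conjugating $w^pv^{qk}$ by $x$ gives $w^qv^{pk}=w^pv^{qk}$. As $q-p=1$, this says $w=v^k$. Hence $xw^qx^{-1}=w^p$. Computing $xw^{pq}x^{-1}$ in two ways gives $w^{q^2}=w^{p^2}$, and $q^2-p^2=p+q$.
\end{proof}

\begin{lemma}\label{group}
The group presented by $\E_{p,k}$ is also defined by the relations of $\PP$ together with
$$w^{p+q}=1,\qquad xwx^{-1}=w^{-1},\qquad yw^ky^{-1}=w .$$
In particular, if $p+q$ divides $k$, then $w=1$ and $\E_{p,k}$ presents $\Pi$.
\end{lemma}

\begin{proof}
Put $v=ywy^{-1}$. Conjugating the second relation of $\E_{p,k}$ by $y$ gives $xv^qx^{-1}=v^p$. By the first relation $x$ commutes with $x^ny^{-2m}$, which equals $w^pv^{qk}$ by the third. Lemma \ref{trick} now gives $w=v^k$, $w^{p+q}=1$ and $x^n=y^{2m}$. Finally $xw^px^{-1}=w^{-p}$ and $p$ is prime to $p+q$, so $x$ inverts $w$. Conversely, the listed relations clearly imply those of $\E_{p,k}$.
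\end{proof}

\section{Computing $\pi_2(X_{\E_{p,k}})$}\label{compute}

Put
$$\alpha=px-q,\qquad\beta=p+qk\,y,\qquad M=q^{2n}-p^{2n}.$$
As $x^{2n}=1$, the integer $M$ is a multiple of $\alpha$ in $\Z[B]$. In particular $\alpha$ is invertible in $\Q\Pi$. Note also that $M\equiv1\bmod p$, and that $p+q$ divides $M$.

Let $\vec{F_1},\vec{F_2},\vec{F_3}$ correspond to the relations of $\E_{p,k}$, and let $\vec{e_w}$ be the 1--cell of $w$. Evaluating the Fox derivatives in $\Z\Pi$, with $w\mapsto1$, gives
\begin{equation}\label{fox}
\vec{F_1}\mapsto\partial_2\vec{E_1},\qquad \vec{F_2}\mapsto\alpha\vec{e_w},\qquad \vec{F_3}\mapsto\partial_2\vec{E_2}-\beta\vec{e_w},
\end{equation}
where $\partial_2$ is the boundary map of $\widetilde{X_\PP}$. Define a left ideal
$$J=J_{p,k}=\{\gamma\in\Z\Pi\mid\gamma\tau\beta\in\Z\Pi\alpha\}.$$
It contains $M$, and it contains $\Sigma$ because $\Sigma\tau=0$.

\begin{lemma}\label{kernel}
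The kernel of {\rm(\ref{fox})} is $J\alpha^{-1}\vec u_{p,k}$, where
$$\vec u_{p,k}=\alpha\,(u_1\vec{F_1}+\tau\beta\alpha^{-1}\vec{F_2}+\tau\vec{F_3})$$
has annihilator $\Q\Sigma$ in $\Q\Pi$. If $p+q$ divides $k$ and $M$ is prime to $|\Pi|$, then $J$ is projective of rank one, and $X=X_{\E_{p,k}}$ satisfies $(\pi_2(X),\kappa_X)\cong T(J)$.
\end{lemma}

\begin{proof}
By Lemma \ref{stanpi2}, $\sum\gamma_i\vec{F_i}$ is in the kernel exactly when $\gamma_1\vec{E_1}+\gamma_3\vec{E_2}=\gamma\vec u$ for some $\gamma\in\Z\Pi$, and $\gamma_2\alpha=\gamma\tau\beta$. This gives the first statement.

Under the further hypotheses, $J$ has finite index prime to $|\Pi|$, so it is projective \cite{Swan}. Collapsing $w$ gives a map $X\to X_\PP$ with $\vec{F_1},\vec{F_2},\vec{F_3}\mapsto\vec{E_1},0,\vec{E_2}$. It induces the identity on $\Pi$, and on $\pi_2$ it is the inclusion $J/\Z\Sigma\subset\Z\Pi/\Z\Sigma$. It takes $\kappa_X$ to $\kappa_0$, so $\delta\kappa_X=\eta$ by naturality.
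\end{proof}

We now compute $J\alpha^{-1}$ one prime at a time. Let $V=\Z\Pi/\Z\Pi\alpha$. Then $J$ is the annihilator of the class of $\tau\beta$ in $V$. Elements of $\Z[B]$ commute with $\alpha$, so they act on $V$ by right multiplication.

\begin{lemma}\label{away}
Let $s$ be a prime. If $k$ is divisible by the largest power of $s$ dividing $M$, then $J_s\alpha^{-1}=\Z_s\Pi$.
\end{lemma}

\begin{proof}
If $s\nmid M$ then $\alpha$ is a unit of $\Z_s\Pi$, and there is nothing to prove. Otherwise $p$ is a unit and $\beta\equiv p$ modulo $M\Z_s\Pi$. So $J_s$ is the annihilator of the class of $\tau$. Now $\tau$ divides $p(x-1)=\alpha+1$ in $\Z[B]$, so right multiplication by $\tau$ is an automorphism of $V$. Hence $J_s=\Z_s\Pi\alpha$.
\end{proof}

Let $\ell\nmid|\Pi|$ be a prime, and let $\zeta\in\Z_\ell$ satisfy $\zeta^{2n}=1$ and $\zeta\neq\pm1$. Let $\varepsilon,\varepsilon'\in\Z_\ell[\langle x\rangle]$ be the orthogonal idempotents of the characters $x\mapsto\zeta$ and $x\mapsto\zeta^{-1}$. Then $y\varepsilon=\varepsilon'y$. Since $\tau$ divides $x-1$, the elements $\tau\varepsilon$ and $\tau\varepsilon'$ are units of $\Z_\ell[B]\varepsilon$ and $\Z_\ell[B]\varepsilon'$ respectively. Let $\sigma$ be the inverse of the first, and put
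$$\xi=\tau y\sigma\in\varepsilon'\,\Z_\ell\Pi\,\varepsilon .$$
Then $\xi^2=0$, and $\xi$ does not depend on $p$ or $k$.

\begin{lemma}\label{unip}
Suppose that $p\zeta-q$ has $\ell$--adic valuation $e\geq1$. Then $\ell\nmid p+q$, and
$$J_\ell\,\alpha^{-1}=\Z_\ell\Pi\,(1+k\lambda\xi),\qquad\text{where}\quad\lambda=-\frac{q\,(p\zeta^{-1}-q)}{p\,(p\zeta-q)}$$
has valuation $-e$.
\end{lemma}

\begin{proof}
Modulo $\ell$ we have $p(\zeta-1)\equiv1$ and $q\equiv p\zeta$, and distinct $2n$-th roots of unity remain distinct. So $p$, $q$, $p+q$ and $p\zeta^{-1}-q$ are units. Also $\alpha\equiv p(x-\zeta)$, so $\alpha(1-\varepsilon)$ is a unit of $\Z_\ell[\langle x\rangle](1-\varepsilon)$. Hence $1$ and $\varepsilon$ have the same class in $V_\ell$.

Right multiplication by $p^{-1}\sigma$ is thus an automorphism of $V_\ell$. It takes the class of $\tau\beta$ to that of $\varepsilon+(qk/p)\xi$, which is the class of $1+(qk/p)\xi$. Therefore
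$$J_\ell=\Z_\ell\Pi\,\alpha\,\big(1-(qk/p)\xi\big).$$
Finally, $\alpha\xi\alpha^{-1}=(p\zeta^{-1}-q)(p\zeta-q)^{-1}\xi$.
\end{proof}

\section{Adelic decompositions}\label{adel}

Let $G$ be a finite group and write $A=\Q G=\prod A_i$ as a product of simple algebras. Call $A_i$ \emph{definite} if it is a totally definite quaternion algebra. Put $\hat A=A\otimes\hat\Z$. A superscript $1$ denotes the group of elements of reduced norm $1$. For a full lattice $L\subset A$ and $g\in\hat A^\times$, let $Lg$ be the lattice whose completion at each prime $s$ is $L_sg_s$. We use the following classical facts.

\begin{enumerate}
\item[(F1)] Up to isomorphism, the rank one projective $\Z G$--modules are the lattices $\Z G\,g$ with $g\in\hat A^\times$ \cite{Swan}. Two of them, $\Z G\,g$ and $\Z G\,g'$, are stably isomorphic if and only if $\nr(g')\in\nr(\widehat{\Z G}{}^\times)\nr(g)\nr(A^\times)$ \cite{Froh}. Hence the rank one projectives stably isomorphic to a projective lattice $L$ are the $Lg$ with $g\in\hat A^1$.
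\item[(F2)] (Strong approximation \cite[Theorem 7.12]{PR}.) If $A_i$ is not definite, then $A_i^1$ is dense in $\hat A_i^1$. If $A_i$ is definite and split at a finite place $\mathfrak p$ of its centre, then $A_{i,\mathfrak p}^1A_i^1$ is dense in $\hat A_i^1$.
\end{enumerate}

For each definite $A_i$, fix a place $\mathfrak p_i$ and an identification $A_{i,\mathfrak p_i}=M_2(\Q_{\ell_i})$. For $c\in\Q_{\ell_i}$, let $U_i(c)\in\hat A_i^1$ equal $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$ at $\mathfrak p_i$ and $1$ at all other places.

\begin{lemma}\label{twist}
Let $L\subset A$ be a projective lattice, and let $P$ be a rank one projective module stably isomorphic to $L$. There are $c_i\in\Q_{\ell_i}$ such that $P\cong Lh$ for every $h\in\hat A^1$ whose component in each definite $\hat A_i$ is $U_i(c_i)$.
\end{lemma}

\begin{proof}
By (F1), $P\cong Lg$ with $g=(g_i)\in\hat A^1$. The stabiliser of $L$ in $\hat A^1$ is open, so it contains a product of compact open subgroups $\K_i\subset\hat A^1_i$. For definite $A_i$, Lemma \ref{horo} in Appendix \ref{app} gives $c_i$ with $g_i\in\K_iU_i(c_i)A_i^1$. For the other components, (F2) gives $g_i\in\K_ih_iA_i^1$, whatever $h_i$ is. So $Lg=Lha$ for some $a\in A^1$, and $Lha\cong Lh$.
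\end{proof}

We return to $\Pi$. Its irreducible representations have degree at most two. Those of degree two have the form
$$x\mapsto\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix},\qquad y\mapsto\begin{pmatrix}0&\mu\\1&0\end{pmatrix},\qquad\zeta\neq\pm1,\quad\mu^m=\zeta^n.$$
Such a representation belongs to a definite component exactly when its image lies in $SU(2)$, that is, when $\mu=-1$. So the definite components are distinguished by the order $d$ of $\zeta$, and we index them by $d$.

For each of them choose a prime $\ell_d\equiv1\bmod|\Pi|$, all distinct, and $\zeta_d\in\Z_{\ell_d}$ of order $d$. The displayed matrices, with $\zeta=\zeta_d$ and $\mu=-1$, give a place $\mathfrak p_d$ and an identification $A_{d,\mathfrak p_d}=M_2(\Q_{\ell_d})$.

Let $\xi_d$ be the element $\xi$ of \S\ref{compute} for $(\ell_d,\zeta_d)$. At $\mathfrak p_d$ it is a unit multiple of $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. It vanishes at every other place over $\ell_d$ of a definite component, since $\zeta_d$ is not an eigenvalue of $x$ there.

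Given $c_d\in\Q_{\ell_d}$, we may therefore choose $a_d\in\Q_{\ell_d}$ so that
\begin{equation}\label{hdef}
h_{\ell_d}=1+a_d\xi_d,\qquad h_s=1\ \text{ for all other primes }s
\end{equation}
defines an element $h$ with definite components $U_d(c_d)$. It has reduced norm $1$, because $\xi_d$ is nilpotent.

\begin{lemma}\label{choose}
Let $h$ be as in {\rm(\ref{hdef})}. Let $p_0,k_0$ be integers, and let $\Delta$ be a positive integer prime to all $\ell_d$. There are $p\geq1$ and $k$ such that{\rm:}
\begin{enumerate}
\item[\rm(i)] $p\equiv p_0$ and $k\equiv k_0$ modulo $\Delta$;
\item[\rm(ii)] the largest divisor of $p+q$ prime to $\Delta$ divides $k$;
\item[\rm(iii)] $J_s\alpha^{-1}=\Z_s\Pi\,h_s$ for every prime $s\nmid\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $e_d\geq1$ with $a_d\in\ell_d^{-e_d}\Z_{\ell_d}$. As $\zeta_d-1$ is a unit, the Chinese remainder theorem gives $p\geq1$ with $p\equiv p_0\bmod\Delta$ such that each $p\zeta_d-q=p(\zeta_d-1)-1$ has valuation $e_d$. Let $\lambda_d$ be the corresponding number in Lemma \ref{unip}. Let $M'$ be the largest divisor of $M$ prime to $\Delta\prod\ell_d$. Now choose $k$ with
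$$k\equiv k_0\bmod\Delta,\qquad k\equiv0\bmod M',\qquad k\lambda_d-a_d\in\Z_{\ell_d}.$$
The last condition is a congruence modulo $\ell_d^{e_d}$, so these conditions are compatible.

Since $p+q$ divides $M$ and is prime to each $\ell_d$, we have (ii). The lattice $\Z_\ell\Pi(1+a\xi)$ depends only on $a$ modulo $\Z_\ell$, so (iii) follows from Lemmas \ref{away} and \ref{unip}.
\end{proof}

\section{The $D(2)$ property for $Q_{4n}$}\label{D2}

\begin{lemma}\label{all}
Every stably free $\Z\Pi$--module $P$ of rank one is isomorphic to some $J_{p,k}$, where $p+q$ divides $k$ and $M$ is prime to $|\Pi|$.
\end{lemma}

\begin{proof}
By Lemma \ref{twist}, $P\cong\Z\Pi\,h$ with $h$ as in (\ref{hdef}). Apply Lemma \ref{choose} with $\Delta=|\Pi|$ and $p_0=k_0=0$. Then $M\equiv p+q\equiv1\bmod|\Pi|$, so $p+q$ divides $k$. By Lemma \ref{away}, statement (iii) also holds for the primes dividing $\Delta$. Hence $J\alpha^{-1}=\Z\Pi\,h$.
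\end{proof}

Combining Lemmas \ref{reduce}, \ref{group}, \ref{kernel} and \ref{all}, we obtain the following. The case $m=1$ is Theorem A.

\begin{thm}\label{prism}
Every $D(2)$--complex $Y$ with fundamental group $\Pi(n,m)$ is homotopy equivalent to the wedge of $X_{\E_{p,k}}$ with $\chi(Y)-1$ copies of $S^2$, for some $p\geq1$ and some multiple $k$ of $2p+1$.
\end{thm}

\section{Other groups with periodic cohomology}\label{other}

By the classification \cite{Miln} (see also \cite{Nich1}), a finite group with 4--periodic cohomology is the product of a cyclic group of coprime order with one of the following:
\begin{enumerate}
\item[(a)] a cyclic group, a dihedral group $D_{4n+2}$, a binary polyhedral group $\widetilde T,\widetilde O,\widetilde I$, or $P'_{8\cdot3^j}$;
\item[(b)] $Q_{4n}$, or $C_n\rtimes C_{2^j}$ with $n$ odd, $j\geq3$, and the generator acting by inversion;
\item[(c)] $P''_{48n}$, with $n\geq3$ odd;
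\item[(d)] $Q(8a,b,c)$.
\end{enumerate}
The finite 3--manifold groups all occur under (a) and (b), by \cite{Miln} and the elliptisation theorem.

Nicholson \cite[\S1]{Nich1} proves that the groups under (a) have balanced presentations and the $D(2)$ property. He also proves that a group under (c) has the $D(2)$ property if it has a balanced presentation \cite[Corollary B and the list following it]{Nich1}. The groups under (b) are the groups $\Pi(n,m)$: this is $Q_{4n}\times C_m$ for $m$ odd, and $C_n\rtimes C_{4m}$ for $n$ odd. They are covered by Theorem \ref{prism}. It remains to treat (c) and (d).

\begin{lemma}\label{octa}
Let $n=2p+1\geq3$, and let $m$ be prime to $6n$. Choose $j$ with $9-4j=\pm m$, and let $u$ be the word $(xy)^3x^{-2j}$. Then
$$P''_{48n}\times C_m\cong\langle x,y\mid x^2=y^4,\ \ xu^px^{-1}=u^q\rangle .$$
\end{lemma}

\begin{proof}
In the presented group $x^2$ is central. So $u^{p^2}=u^{q^2}$, whence $u^n=1$ and $x$ inverts $u$. As $xy$ commutes with $u$, the subgroup $\langle u\rangle$ is normal. The quotient $E$ is a central extension of $S_4$ by $\langle x^2\rangle$, and its abelianisation has order $2m$. The Schur multiplier of $S_4$ has order $2$, so $|[E,E]|\leq24$. The presented group therefore has order at most $48nm$.

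The group $P''_{48n}$ is the fibre product $\widetilde O\times_{S_3}D_{6n}$. Take generators $x_1,y_1$ of $\widetilde O$ with $x_1^2=y_1^4=-1$ and $(x_1y_1)^3=(-1)^j$. Take reflections $x_2,y_2$ generating $D_{6n}$, with the same images in $S_3$. Writing $C_m$ additively, send $x\mapsto(x_1,x_2,2)$ and $y\mapsto(y_1,y_2,1)$. Then $u\mapsto(1,(x_2y_2)^3,0)$, and both relations hold. The image of $u$ generates the kernel of the projection to $\widetilde O\times C_m$, and the images of $x,y$ generate that quotient. So the map is onto, and hence an isomorphism.
\end{proof}

For (d), the numbers $8a,b,c,m$ are pairwise coprime. Put $n=2a$ and $f=bc$, and choose $r$ with $r\equiv1\bmod b$ and $r\equiv-1\bmod c$. Then
$$G=Q(8a,b,c)\times C_m=\langle w\mid w^f\rangle\rtimes\Pi(n,m),\qquad xwx^{-1}=w^{-1},\quad ywy^{-1}=w^r .$$
If $f=1$ this is $\Pi(n,m)$, so we assume $f>1$.

\begin{lemma}\label{milnorpres}
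If $p+q=ff'$, where $f'$ divides $k$ and $k\equiv r\bmod f$, then $\E_{p,k}$ presents $G$. In particular $G$ has the balanced presentation $\E_{(f-1)/2,\,r}$.
\end{lemma}

\begin{proof}
By Lemma \ref{group}, $w^f=yw^{kf}y^{-1}=1$. Since $r^2\equiv1\bmod f$, the relations listed there become those of $G$.
\end{proof}

\begin{lemma}\label{milnorD2}
If $a$ is even, then $G$ has the $D(2)$ property.
\end{lemma}

\begin{proof}
Put $A=\Q G$ and $\omega=\frac1f\sum_{i=0}^{f-1}w^i$. This is a central idempotent with $\omega A=\Q\Pi$.

We first check that every definite component of $A$ lies in $\omega A$. Otherwise there is a representation $\rho\colon G\to SU(2)$ with $\rho(w)\neq1$. As $\rho(x)$ inverts the non-central element $\rho(w)$, we have $\rho(x)^2=-1$. Since $4\mid n$, it follows that $\rho(y^m)^2=\rho(x)^n=1$, so $\rho(y^m)$ is central. But $m$ is odd, so $y^m$ inverts $x$. This gives $\rho(x)^2=1$, a contradiction.

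Let $S$ be the set of primes dividing $|G|$. Put $p_0=(f-1)/2$. Choose $k_0\equiv r\bmod f$ divisible by the part of $(p_0+1)^{2n}-p_0^{2n}$ prime to $|G|$. In \S\ref{stan} take $X_0=X_{\E_{p_0,k_0}}$, and let $\partial_0$ be its second boundary map. Write $\vec u_0=\vec u_{p_0,k_0}$. On the $\omega$--component $\partial_0$ is given by (\ref{fox}). Lemmas \ref{kernel} and \ref{away} therefore give
$$\omega\pi_{0,s}=\Z_s\Pi\,\vec u_0\qquad(s\notin S).$$
Since $\omega(L\otimes\Q)\cong\Q v_0\oplus\Q\Pi\vec u_0$, we may identify $L\otimes\Q$ with $A$ so that the quotient map $A\to\pi_0\otimes\Q$ sends $\omega$ to $\vec u_0$.

Let $P$ be a rank one projective stably isomorphic to $L$. Choose the primes $\ell_d$ outside $S$. By Lemma \ref{twist}, $P\cong Lh$, where $h$ is given by (\ref{hdef}) on $\omega\hat A$ and is $1$ on $(1-\omega)\hat A$. Thus $T(P)\cong(\pi',\kappa_0)$, where $\pi'\subset\pi_0\otimes\Q$ is the lattice with
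$$\pi'_s=\pi_{0,s}\quad(s\in S),\qquad\pi'_s=(1-\omega)\pi_{0,s}\oplus\Z_s\Pi\,h_s\vec u_0\quad(s\notin S).$$
Here we identify $H^3(G;\pi')$ and $H^3(G;\pi_0)$ with $\bigoplus_{s\in S}H^3(G;\pi_{0,s})$.

Apply Lemma \ref{choose} with $\Delta=|G|^N$, where $N\geq2$ is large. Then $(p+q)/f$ is an integer prime to $|G|$, so $\E_{p,k}$ presents $G$ by Lemma \ref{milnorpres}. Let $X$ be its Cayley complex, $\partial$ its second boundary map, and $\pi=\ker\partial$. If $j\equiv j_0\bmod f$, the Fox derivatives of $w^j$ and $w^{j_0}$ differ by $(j-j_0)\omega$. Hence
$$(1-\omega)(\partial-\partial_0)=0,\qquad\partial\equiv\partial_0\bmod\Delta/f .$$
Define an isomorphism $\theta\colon\pi_0\otimes\Q\to\pi\otimes\Q$ to be the identity on the $(1-\omega)$--component, and to send $\vec u_0$ to $\vec u_{p,k}$. By Lemmas \ref{kernel} and \ref{choose}(iii), $\theta(\pi'_s)=\pi_s$ for $s\notin S$.

Now let $s\in S$. Both $\partial$ and $\partial_0$ map $(\Z_sG)^3$ onto the module of 1--cycles, which is a pure sublattice of the 1--chains. By projectivity $\partial=\partial_0\circ\Phi$, for an endomorphism $\Phi$ of $(\Z_sG)^3$ congruent to $1$ modulo $\Delta/f$. So $\Phi$ is invertible. It gives an isomorphism of the completed chain complexes which is the identity in degrees $0$ and $1$. It therefore takes $\pi_s$ onto $\pi_{0,s}$, and the $s$--part of $\kappa_X$ to that of $\kappa_0$.

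As $N\to\infty$ we have $\Phi\to1$ and $\vec u_{p,k}\to\vec u_0$ in the $s$--adic topology. So for large $N$ the map $\Phi\theta$ is an automorphism of $\pi_{0,s}$ congruent to $1$ modulo $|G|$. Such a map acts trivially on $H^3(G;\pi_{0,s})$. Hence $\theta(\pi'_s)=\pi_s$, and $\theta$ takes the $s$--part of $\kappa_0$ to that of $\kappa_X$.

As $S$ is finite, one value of $N$ serves for all $s\in S$. Then $(\pi_2(X),\kappa_X)\cong T(P)$, and Lemma \ref{reduce} completes the proof.
\end{proof}

Finally, if $a$ is odd and at most one of $a,b,c$ exceeds $1$, then $Q(8a,b,c)\cong Q_{8abc}$, which falls under (b). This proves Theorem B.

\section{Presentations containing the relation $y^2=x^n$}\label{conj}

We prove Theorem C by counting. The lower bound comes from Eichler's mass formula, as in \cite{Nich2}.

Let $G=Q_{4n}$, and let $H$ be the definite component of $\Q G$ in which $x$ has order $2n$. Its centre $K$ is the maximal real subfield of $\Q(\zeta_{2n})$. Let $r$ be the degree of $K$ and $\delta_K$ its root discriminant. Fix a maximal order $\OO\subset H$ containing the image of $\Z G$.

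If $X$ is the Cayley complex of a balanced presentation of $G$, then $\pi_2(X)\cong P/P^G$ with $P$ projective of rank one, by Lemma \ref{reduce}. The central involution acts as $-1$ on $\OO$, so the image of $\OO\otimes_{\Z G}P^G$ in the torsion free module $\OO\otimes_{\Z G}P$ is zero. Thus
$$I(X):=\OO\otimes_{\Z G}\pi_2(X)\cong\OO\otimes_{\Z G}P$$
is a locally free $\OO$--module of rank one.

\begin{lemma}\label{few}
As $X$ ranges over the presentations $\langle x,y\mid y^2=x^n,\ W\rangle$ of $Q_{4n}$, with all identifications of the presented group with $G$, the module $I(X)$ takes at most $16^r$ values up to isomorphism.
\end{lemma}

\begin{proof}
The element $y^2$ is central. It is non-trivial, as otherwise $y$ would be central and $G$ abelian. So it maps to $-1\in H$, and the Fox derivative $1+y$ of the first relator is non-zero in $H$. Taking the coefficient of the 2--cell of $W$ therefore embeds $I(X)$ in $\OO$ as a left ideal.

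The $G$--cover of the Cayley complex of $\Gamma=\langle x,y\mid y^2=x^n\rangle$ has first homology $\ker(\Gamma\to G)^{\rm ab}$. Since $y^2$ is central in $\Gamma$, this module is killed by $y^2-1$. So some element of $\pi_2(X)$ has $W$--coefficient $y^2-1$, and our ideal contains $2$. Being locally principal, it is generated by $2$ and one further element. There are at most $|\OO/2\OO|=16^r$ such ideals.
\end{proof}

\begin{lemma}\label{many}
As $X$ ranges over the $X_{\E_{p,k}}$ of Theorem {\rm A}, the module $I(X)$ takes at least $(\delta_K^{3/2}/8\pi^2)^r$ values up to isomorphism.
\end{lemma}

\begin{proof}
Each $g\in\hat H^1$, extended by $1$ on the other components, gives a stably free module $\Z G\,g$ by (F1). By Lemmas \ref{all} and \ref{kernel}, every lattice $\OO g$ therefore occurs as some $I(X)$. These represent exactly the left ideal classes of $\OO$ whose reduced norm is trivial in the narrow class group.

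Let $h_K$ and $h_K^+$ be the class number and narrow class number of $K$. By Eichler's formula and its refinement by Vign\'eras \cite{Vign} (see \cite[\S5]{KN}), these classes have total mass
$$\frac{2\,\zeta_K(2)\,\delta_K^{3r/2}}{(2\pi)^{2r}}\cdot\frac{h_K}{h_K^+}\prod_{\mathfrak p\text{ ramified in }H}(N\mathfrak p-1).$$
Each class has mass at most $1$, and $h_K^+\leq2^rh_K$. The bound follows.
\end{proof}

Theorem C now follows whenever $\delta_K^{3/2}>128\pi^2$, and so whenever $\delta_K\geq120$. Let $n\geq600$. The root discriminant of $\Q(\zeta_{2n})$ is
$$\delta'=n\prod_{s\mid n,\ s\text{ odd prime}}s^{-1/(s-1)},$$
and its different over $K$ is generated by $\zeta_{2n}-\zeta_{2n}^{-1}$.

If $n$ is a prime power, then $\delta_K\geq\delta'/2\geq n/(2\sqrt3)>120$. Otherwise that generator is a unit, and $\delta_K=\delta'$. If $n$ has at most four odd prime factors, then $\delta'\geq n/4.6>120$. If it has more, then $\delta'\geq\sqrt n\geq\sqrt{15015}>120$. This proves Theorem C.

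\begin{appendices}
\section{Unipotent orbits}\label{app}

The following is an $\ell$--adic form of the minimality of the horocycle flow on a compact quotient \cite{Hedl}. Statements of this kind are well known in homogeneous dynamics, where they are deduced from mixing. We give an elementary version of that argument.

\begin{lemma}\label{horo}
Let $H$ be a totally definite quaternion algebra, and let $\mathfrak p$ be a place of its centre with $H_{\mathfrak p}=M_2(\Q_\ell)$. Let $\U\subset SL_2(\Q_\ell)\subset\hat H^1$ be the lower unitriangular group. Then $\hat H^1=\K\,\U H^1$ for every compact open subgroup $\K$ of $\hat H^1$.
\end{lemma}

\begin{proof}
Since $H$ is definite, $H^1$ is discrete and cocompact in $\hat H^1$. So $Z=\hat H^1/H^1$ is compact and carries an invariant probability measure $\mu$ of full support.

Shrinking $\K$, we may assume that $\K=\K_{\mathfrak p}\times\K'$, where $\K_{\mathfrak p}$ is a proper principal congruence subgroup of $SL_2(\Z_\ell)$ and $\K'$ is trivial at $\mathfrak p$. The $\K$--orbits in $Z$ are open. Hence there is a finite number $b$ of $\K$--invariant subsets of $Z$, and each is open and closed.

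Put $a=\operatorname{diag}(\ell,\ell^{-1})\in SL_2(\Q_\ell)$. For a $\K$--invariant set $\Omega$, put $\Theta\Omega=\K a\Omega$. Then $\mu(\Theta\Omega)\geq\mu(\Omega)$, with equality only if $\Theta\Omega=a\Omega$.

Suppose that $\Omega$ is non-empty and $\mu(\Theta^b\Omega)=\mu(\Omega)$. Then $\Omega,a\Omega,\dots,a^b\Omega$ are all $\K$--invariant. Two of them coincide, so $a^j\Omega=\Omega$ for some $j\geq1$. The conjugates of $\K_{\mathfrak p}$ by powers of $a^j$ exhaust both unitriangular groups. Thus $\Omega$ is invariant under $SL_2(\Q_\ell)$. This is a normal subgroup of $\hat H^1$, so by (F2) all of its orbits in $Z$ are dense. Hence $\Omega=Z$.

It follows that $\mu(\Theta^i\Omega)$ increases strictly over every $b$ steps until $\Theta^i\Omega=Z$. It takes at most $b$ values. So with $e=b^2$ we have $\Theta^e\Omega=Z$ for every non-empty $\K$--invariant $\Omega$.

Each element of $\K_{\mathfrak p}$ is an upper triangular element of $\K_{\mathfrak p}$ times an element of $\U$. Conjugation by $a$ keeps the first factor in $\K_{\mathfrak p}$, normalises $\U$, and fixes $\K'$. Hence $\K a\K\,\U\subset\K\,\U a$. If $z_0\in Z$ is the base point, induction gives $\Theta^i(\K a^{-e}z_0)\subset\K\,\U a^{i-e}z_0$. Taking $i=e$ gives $Z=\K\,\U z_0$.
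\end{proof}
\end{appendices}

\begin{thebibliography}{99}

\bibitem{BBMN} L. Bartholdi, M.R. Bridson, R. Mikhailov, J. Nicholson, \emph{Two-generator presentations with a relation gap}, arXiv:2610.23637.

\bibitem{Bass} H. Bass, \emph{Algebraic $K$-theory}, Benjamin, 1968.

\bibitem{Beyl} F.R. Beyl, N. Waller, \emph{A stably free nonfree module and its relevance for homotopy classification, case $Q_{28}$}, Algebr. Geom. Topol. 5 (2005), 899--910.

\bibitem{Froh} A. Fr\"ohlich, \emph{Locally free modules over arithmetic orders}, J. Reine Angew. Math. 274/275 (1975), 112--124.

\bibitem{Hedl} G.A. Hedlund, \emph{Fuchsian groups and transitive horocycles}, Duke Math. J. 2 (1936), 530--542.

\bibitem{Hill} J.A. Hillman, \emph{Nilpotent groups with balanced presentations. II}, arXiv:2107.09985.

\bibitem{HN} T. Hofmann, J. Nicholson, \emph{Exotic presentations of quaternion groups and Wall's D2 problem}, arXiv:2507.15999.

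\bibitem{Ivan} S.V. Ivanov, \emph{A six-cell counterexample to Wall's $D(2)$ problem and its covers}, arXiv:2612.00660.

\bibitem{John} F.E.A. Johnson, \emph{Stable modules and the $D(2)$-problem}, London Math. Soc. Lecture Note Ser. 301, Cambridge University Press, 2003.

\bibitem{KN} M. Kirschmer, G. Nebe, \emph{Quaternary quadratic lattices over number fields}, arXiv:1705.06525.

\bibitem{MW} S. Mac Lane, J.H.C. Whitehead, \emph{On the 3-type of a complex}, Proc. Nat. Acad. Sci. U.S.A. 36 (1950), 41--48.

\bibitem{MP} W.H. Mannan, T. Popiel, \emph{An exotic presentation of $Q_{28}$}, Algebr. Geom. Topol. 21 (2021); arXiv:1901.10786.

\bibitem{MS} C.F. Miller III, P.E. Schupp, \emph{Some presentations of the trivial group}, Contemp. Math. 250 (1999), 113--115.

\bibitem{Miln} J. Milnor, \emph{Groups which act on $S^n$ without fixed points}, Amer. J. Math. 79 (1957), 623--630.

\bibitem{Neum} B.H. Neumann, \emph{Some finite groups with few defining relations}, J. Austral. Math. Soc. Ser. A 38 (1985), 230--240.

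\bibitem{Nich1} J. Nicholson, \emph{On CW-complexes over groups with periodic cohomology}, Trans. Amer. Math. Soc. 374 (2021); arXiv:1905.12018.

\bibitem{Nich2} J. Nicholson, \emph{Cancellation for $(G,n)$-complexes and the Swan finiteness obstruction}, arXiv:2005.01664.

\bibitem{OAI} OpenAI, \emph{A counterexample to Wall's $D(2)$ problem}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{PR} V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Swan} R.G. Swan, \emph{Induced representations and projective modules}, Ann. of Math. 71 (1960), 552--578.

\bibitem{Vign} M.-F. Vign\'eras, \emph{Simplification pour les ordres des corps de quaternions totalement d\'efinis}, J. Reine Angew. Math. 286/287 (1976), 257--277.

\bibitem{Wall} C.T.C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. 81 (1965), 56--69.

\end{thebibliography}

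\end{document}
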